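\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}

\begin{document}

\title[A short proof of strong uniqueness]
{A Short Proof of Strong Uniqueness for Instantaneously Complete Chern-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E30; Secondary 53C55, 53E20}
\keywords{Chern-Ricci flow, K\"ahler-Ricci flow, strong uniqueness, maximum principle}

\begin{abstract}
We give a short, self-contained proof of the strong uniqueness theorem of Huang and Peng for instantaneously complete Chern-Ricci flows. The two flows are compared directly, by applying a maximum principle to one weighted time integral of their volume ratios. No reference metric is used, so the curvature, comparison and positivity hypotheses of the theorem can all be dropped, together with its restriction on time. Thus a Hermitian metric which is K\"ahler outside a compact set is the initial value of at most one smooth instantaneously complete Chern-Ricci flow.
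\end{abstract}

\maketitle

\section{Introduction}

Whether a Ricci flow is determined by its initial metric is one of the first questions about the equation. Hamilton \cite{Hamilton} showed that it is on closed manifolds. For complete noncompact flows, uniqueness was proved under bounded curvature by Chen and Zhu \cite{CZ}, see also Kotschwar \cite{Kotschwar}, and under a $C/t$ curvature bound by Lee \cite{Lee}.

One speaks of strong uniqueness when no bounds are imposed on the solutions. Chen \cite{Chen} obtained results of this kind in dimensions two and three. Topping \cite{Topping} proved that an arbitrary metric on a surface is the initial value of at most one instantaneously complete Ricci flow. In all dimensions, Huang and Peng \cite{HPb} treated complete initial metrics with lower bounds on Ricci curvature and injectivity radius.

This paper concerns the Chern-Ricci flow of Gill \cite{Gill} and Tosatti and Weinkove \cite{TW}, which includes the K\"ahler-Ricci flow. Uniqueness theorems for K\"ahler-Ricci flows uniformly equivalent to a fixed metric appear in \cite{Fan,CLT}. Instantaneously complete Chern-Ricci flows were constructed by Huang, Lee and Tam \cite{HLT}, and their strong uniqueness was studied by Huang and Peng \cite{HP}.

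We first set up notation, following \cite{HP}. Let $M$ be a connected complex manifold of complex dimension $n$, without boundary. We identify a Hermitian metric $h$ with its form $\omega=\sqrt{-1}\,h_{i\bar j}\,dz^i\wedge d\bar z^j$ and put
\[
 \Ric(\omega):=-\ddbar\log\det(h_{i\bar j}),\qquad
 \mathcal R:=\tr_h\Ric(\omega).
\]
For a real function $f$, let $\Delta_hf:=h^{i\bar j}\partial_i\partial_{\bar j}f$ and $|\partial f|_h^2:=h^{i\bar j}\partial_if\,\partial_{\bar j}f$. Riemannian Ricci tensors and Laplacians carry a superscript $\mathbb R$. The Chern-Ricci flow is the equation
\begin{equation}\label{eqn flow}
 \partial_t\omega=-\Ric(\omega),\qquad\omega(0)=\omega_0 .
\end{equation}
Along it,
\begin{equation}\label{eqn basic}
 \partial_t\log\det(h_{i\bar j})=-\mathcal R,\qquad d\omega(t)=d\omega_0 .
\end{equation}
Hence $\omega(t)$ is K\"ahler on any open set where $\omega_0$ is. Flows are assumed smooth on $M\times[0,S]$, with no uniformity at spatial infinity. A flow is instantaneously complete if $\omega(t)$ is complete for each $t>0$.

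Let $\omega_0$ be K\"ahler outside a compact set. The main theorem of Huang and Peng \cite[Theorem~1.1]{HP} assumes that there is a complete Hermitian metric $\hat\omega$, also K\"ahler outside a compact set, with
\begin{equation}\label{eqn HP}
 \Ric(\hat\omega)\ge-K\hat\omega,\qquad
 \omega_0\le C\hat\omega,\qquad
 \omega_0-s\Ric(\hat\omega)+\ddbar u\ge\beta\hat\omega
\end{equation}
for constants $K\ge0$, $C\ge1$, $s,\beta>0$ and a bounded smooth function $u$. It concludes that two instantaneously complete solutions of \eqref{eqn flow} on $M\times[0,S]$ agree for $t\le\min\{S,s\}$. We prove this theorem in the following stronger form, in which \eqref{eqn HP} does not appear.

\begin{theorem}\label{thm main}
Let $\omega_0$ be a Hermitian metric on $M$ which is K\"ahler outside a compact set. If $\omega_1(t)$ and $\omega_2(t)$ are smooth instantaneously complete solutions of \eqref{eqn flow} on $M\times[0,S]$ with initial metric $\omega_0$, then
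\[
 \omega_1(t)=\omega_2(t)\quad\text{for all}\quad0\le t\le S.
\]
\end{theorem}

For $n=1$ this is Topping's theorem on oriented surfaces. Theorem~\ref{thm main} follows by symmetry from a comparison in which only one flow has to be complete.

\begin{theorem}\label{thm comparison}
Let $\omega_1(t)$ and $\omega_2(t)$ be smooth Chern-Ricci flows on $M\times[0,S]$ with $\omega_1(0)\ge\omega_2(0)$. Suppose that $\omega_1(t)$ is instantaneously complete and that $\omega_1(0)$ is K\"ahler outside a compact set. Then
\[
 \Psi(x,t):=\int_0^t\log\frac{\omega_1(\tau)^n}{\omega_2(\tau)^n}(x)\,d\tau\ge0
 \quad\text{on}\quad M\times[0,S].
\]
\end{theorem}

The recent preprint \cite{Currents} considers K\"ahler-Ricci flows from positive closed currents with vanishing Lelong numbers, and announces an extension to all dimensions of the Topping-Yin uniqueness theorem for initial measures. Its full text was not available to us. It may overlap with the K\"ahler case of Theorem~\ref{thm main}, and we have not been able to compare the proofs.

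Here is the idea of our proof. The function $\Psi$ is a supersolution of the heat equation of $\omega_1(t)$, but nothing is known about its growth. In \cite{HP} this is dealt with by bounding the potential of each flow relative to $\hat\omega$. An upper bound comes from Laplacian comparison for $\hat\omega$, a lower bound comes from the positivity condition, and a maximum principle for bounded functions finishes the argument. We do not bound either potential. We instead perturb $\Psi$, by means of a weight $1-\varepsilon\tau$, to a function $f$ with
\[
 (\partial_t-\Delta_{h_1(t)})f\ge\varepsilon\int_0^t\tr_{h_1(t)}\omega_2(\tau)\,d\tau .
\]
Where $f<0$, the right-hand side is at least $\varepsilon f^2/(4nt)$. Such an inequality forces $f\ge0$ without any growth condition, and we let $\varepsilon\to0^+$.

Several ingredients are borrowed. The maximum principle comes from Chen's localization \cite{Chen} of Perelman's distance estimate \cite{Perelman}. The use of the scalar curvature bound and the arithmetic-geometric mean inequality to reach a quadratic inequality, with a coefficient that is not integrable at $t=0$, is taken from \cite[Lemma~3.2]{HP}. What we add is the weighted integral, which lets the past of the second flow take the place of the reference metric. No result of these papers is assumed in the proof.

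The following consequences are immediate.

\begin{corollary}\label{cor consequences}
Let $\omega(t)$ be a smooth instantaneously complete solution of \eqref{eqn flow} on $M\times[0,S]$, with $\omega_0$ K\"ahler outside a compact set.
\begin{enumerate}
\item[(i)] A biholomorphism of $M$ preserving $\omega_0$ preserves every $\omega(t)$.
\item[(ii)] If $\omega_0$ is complete and $\Ric(\omega_0)=\lambda\omega_0$ for a constant $\lambda$, then $\omega(t)=(1-\lambda t)\omega_0$ for all $t\in[0,S]$ with $\lambda t<1$.
\end{enumerate}
\end{corollary}

Section~\ref{sec maximum} contains the maximum principle, and Section~\ref{sec comparison} the proofs of both theorems. Consequences and examples are collected in Section~\ref{sec consequences}.

\medskip

{\bf AI disclosure statement.} The argument and the text of this paper were produced by an AI model.

\section{A maximum principle}\label{sec maximum}

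Throughout this section, $\omega(t)$ is a smooth instantaneously complete Chern-Ricci flow on $M\times[0,S]$ which is K\"ahler outside a compact set $Z$. We write $h(t)$ for its metric and
\[
 \Box:=\partial_t-\Delta_{h(t)}.
\]
An upper barrier for a function $\rho$ at a point of spacetime is a smooth function $\bar\rho\ge\rho$, defined near that point and equal to $\rho$ there.

The first lemma is Perelman's distance estimate \cite[Lemma~8.3(a)]{Perelman}, in the barrier form that goes back to Calabi \cite{Calabi}. We give the proof to show that the set $Z$ does no harm.

\begin{lemma}\label{lem exhaustion}
For each $a\in(0,S)$ there is a continuous proper function $\rho:M\times[a,S]\to[0,\infty)$ which has, at every point, an upper barrier $\bar\rho$ satisfying $\Box\bar\rho\ge0$ and $|\partial\bar\rho|_h\le1$ at that point.
\end{lemma}

\begin{proof}
Regard $g(t):=2h(t)$ as a Riemannian metric. Then $|\partial f|_h=|\grad_gf|_g$ for real $f$, and the K\"ahler condition gives
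\begin{equation}\label{eqn outside}
 \partial_tg=-2\Ric_g^{\mathbb R},\qquad\Delta_h=\Delta_g^{\mathbb R}
 \qquad\text{on}\quad M\setminus Z.
\end{equation}
Fix $p\in M$ and let $d(x,t):=d_{g(t)}(p,x)$. For $t_0\in[a,S]$, each closed $g(t_0)$-ball about $p$ is compact, so $g(t)\to g(t_0)$ uniformly on it as $t\to t_0$. In particular, for $t$ near $t_0$ it contains the $g(t)$-ball of half the radius. It follows that $d$ is continuous and proper on $M\times[a,S]$. Choose $r>0$ with $d<r$ on $Z\times[a,S]$.

Suppose that $\ell:=d(x,t)>r$. Let $\gamma:[0,\ell]\to M$ be a unit-speed minimizing $g(t)$-geodesic from $p$ to $x$, and let $\chi(\sigma):=\min\{\sigma/r,1\}$. For small $v\in T_xM$, let $V$ be the parallel field along $\gamma$ with $V(\ell)=v$, and set
\[
 \bar d(\exp_xv,t'):=\text{the $g(t')$-length of }\
 \sigma\mapsto\exp_{\gamma(\sigma)}\bigl(\chi(\sigma)V(\sigma)\bigr).
\]
Here $\exp$ and parallel transport refer to $g(t)$. The curve joins $p$ to $\exp_xv$, so $\bar d$ is an upper barrier for $d$ at $(x,t)$. At this point the first and second variation formulas give $|\partial\bar d|_h=1$ and, as $x\notin Z$,
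\[
 \Box\bar d=\int_0^\ell\Bigl[\tfrac12(\partial_tg)(\dot\gamma,\dot\gamma)
 +\chi^2\Ric_g^{\mathbb R}(\dot\gamma,\dot\gamma)-(2n-1)(\chi')^2\Bigr]d\sigma .
\]
For $\sigma>r$ we have $\chi=1$ and $\gamma(\sigma)\notin Z$, so the integrand vanishes by \eqref{eqn outside}. For $\sigma\le r$ the point $(\gamma(\sigma),t)$ lies in the compact set $\{d\le r\}$. Hence $\Box\bar d\ge-C_0$, with $C_0\ge0$ independent of $(x,t)$.

Take a smooth function $\phi$ which vanishes on $(-\infty,r+1]$, tends to $+\infty$ at $+\infty$, and satisfies $0\le\phi'\le1$ and $\phi''\le1$. Put
\[
 \rho:=\phi(d)+(C_0+1)t.
\]
Near a point with $d\le r$, the function $\rho=(C_0+1)t$ is its own barrier. At a point with $d>r$, take $\bar\rho:=\phi(\bar d)+(C_0+1)t$. Then $|\partial\bar\rho|_h=\phi'\le1$ and $\Box\bar\rho=\phi'\,\Box\bar d-\phi''+C_0+1\ge0$.
\end{proof}

The next proposition is the only maximum principle we need. It is a variant of \cite[Proposition~2.1]{Chen} and a special case of the maximum principles in \cite[Section~2]{HP}. We prove it directly with a barrier of Keller-Osserman type \cite{Keller,Osserman}. Nothing is assumed about $f$ at infinity or at $t=0$.

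\begin{proposition}\label{prop maximum}
Let $f\in C^\infty(M\times(0,S])$ and $c>0$. If $t\,\Box f\ge cf^2$ at every point where $f<0$, then $f\ge0$.
\end{proposition}

\begin{proof}
Fix $a\in(0,S)$ and $R>0$, take $\rho$ from Lemma~\ref{lem exhaustion}, and let $A:=(6S+1)/c$. On the set $\{\rho<R,\ a<t\le S\}$ define
\[
 w:=\frac A{(R-\rho)^2},\qquad y:=\frac A{\log(t/a)},\qquad F:=f+w+y.
\]
Since $f$ is bounded on the compact set $\{\rho\le R\}\subset M\times[a,S]$, the function $F$ tends to $+\infty$ as $\rho\to R$ or $t\to a$.

Suppose that $F<0$ somewhere. Then $F$ attains a negative minimum. Let $\bar w$ and $\bar F$ be obtained by replacing $\rho$ with its upper barrier at the minimum point. Then $\bar F\ge F$ nearby, so $\bar F$ has a local minimum at that point. Thus $\Box\bar F\le0$ there, also if $t=S$. On the other hand, at the same point,
\[
 \Box\bar w=\frac{2A\,\Box\bar\rho}{(R-\rho)^3}-\frac{6A|\partial\bar\rho|_h^2}{(R-\rho)^4}
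 \ge-\frac{6w^2}A,\qquad t\,\Box y=-\frac{y^2}A .
\]
As $-f>w+y$ and $w,y>0$, we get $t\,\Box\bar F\ge c(f^2-w^2-y^2)>0$, a contradiction.

Therefore $f\ge-w-y$. At a fixed point of $M\times(0,S]$, let $R\to\infty$ and then $a\to0^+$.
\end{proof}

As a first application we recover the scalar curvature bound of Chen \cite[Corollary~2.3]{Chen}, which is extended to the present setting in \cite[Corollary~2.4]{HP}.

\begin{corollary}\label{cor scalar}
We have $\mathcal R\ge-n/t$ on $M\times(0,S]$.
\end{corollary}

\begin{proof}
By \eqref{eqn basic}, $\partial_t\Ric(\omega)=\ddbar\mathcal R$. Hence $\Box\mathcal R=|\Ric(\omega)|_h^2\ge\mathcal R^2/n$. Where $f:=t\mathcal R+n$ is negative,
\[
 t\,\Box f\ge t\mathcal R+\frac{(t\mathcal R)^2}n=\frac{f(f-n)}n\ge\frac{f^2}n .
\]
Now apply Proposition~\ref{prop maximum}.
\end{proof}

\section{Potential comparison and strong uniqueness}\label{sec comparison}

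Let $\omega_1$ and $\omega_2$ be as in Theorem~\ref{thm comparison}. In this section $\Box$ and $\mathcal R$ always refer to the complete flow $\omega_1(t)$, whose metric is $h_1(t)$. We measure each flow at time $\tau$ against $\omega_1$ at time $t$. For $j=1,2$ and $\tau,t\in[0,S]$, define functions on $M$ by
\[
 L_j(\tau,t):=n+\log\frac{\omega_j(\tau)^n}{\omega_1(t)^n},\qquad
 T_j(\tau,t):=\tr_{h_1(t)}\omega_j(\tau).
\]
Note that $L_1(t,t)=T_1(t,t)=n$. The operator $\Box$ acts in $(x,t)$ with $\tau$ fixed, and we write $z_+:=\max\{z,0\}$.

\begin{lemma}\label{lem LT}
For $j=1,2$ and $0<t\le S$,
\begin{gather}
 \Box L_j=-\partial_\tau T_j,\label{eqn identity}\\
 L_j\le T_j,\qquad (L_j)_+^2\le4nT_j,\label{eqn AMGM}\\
 \int_0^tL_1(\tau,t)\,d\tau\ge0.\label{eqn L1}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eqn basic} we have $\partial_tL_j=\mathcal R$, while the flow equation for $\omega_j$ gives
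\[
 \Delta_{h_1(t)}L_j=\tr_{h_1(t)}\bigl(\Ric(\omega_1(t))-\Ric(\omega_j(\tau))\bigr)
 =\mathcal R+\partial_\tau T_j .
\]
Subtracting gives \eqref{eqn identity}.

The arithmetic-geometric mean inequality says that $T_j\ge ne^{L_j/n-1}$. This gives \eqref{eqn AMGM}, because $e^{z-1}\ge z$ and $e^{z-1}\ge z_+^2/4$ for all real $z$.

Finally, for $0<\tau\le t$, \eqref{eqn basic} and Corollary~\ref{cor scalar} give
\[
 L_1(\tau,t)=n+\int_\tau^t\mathcal R(\cdot,\sigma)\,d\sigma\ge n+n\log\frac\tau t .
\]
The last expression has integral zero over $\tau\in(0,t)$, which proves \eqref{eqn L1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm comparison}]
Fix $0<\varepsilon<1/S$ and consider the smooth function
\[
 f:=\int_0^t\bigl[L_1(\tau,t)-(1-\varepsilon\tau)L_2(\tau,t)\bigr]\,d\tau .
\]
We differentiate under the integral sign, use \eqref{eqn identity}, and integrate by parts in $\tau$:
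\begin{align*}
 \Box f&=n-(1-\varepsilon t)L_2(t,t)
   -\int_0^t\bigl[\partial_\tau T_1-(1-\varepsilon\tau)\partial_\tau T_2\bigr]\,d\tau\\
 &=(1-\varepsilon t)(T_2-L_2)(t,t)+(T_1-T_2)(0,t)+\varepsilon\int_0^tT_2\,d\tau .
\end{align*}
In the last line, the first term is nonnegative by \eqref{eqn AMGM}, and the second is nonnegative because $\omega_1(0)\ge\omega_2(0)$. Hence
\begin{equation}\label{eqn key}
 \Box f\ge\varepsilon\int_0^tT_2\,d\tau .
\end{equation}

At a point where $f<0$, \eqref{eqn L1} and $0<1-\varepsilon\tau\le1$ give
\[
 0<-f\le\int_0^t(1-\varepsilon\tau)L_2\,d\tau\le\int_0^t(L_2)_+\,d\tau .
\]
By the Cauchy-Schwarz inequality, \eqref{eqn AMGM} and \eqref{eqn key}, it follows that
\[
 f^2\le t\int_0^t(L_2)_+^2\,d\tau\le4nt\int_0^tT_2\,d\tau\le\frac{4n}\varepsilon\,t\,\Box f .
\]
So $f\ge0$ by Proposition~\ref{prop maximum}. Letting $\varepsilon\to0^+$ at a fixed $(x,t)$, we conclude that $\Psi=\int_0^t(L_1-L_2)\,d\tau\ge0$.
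\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Theorem~\ref{thm comparison} applies to the two flows in either order, so $\Psi\equiv0$. Integrating \eqref{eqn flow} in time gives $\omega_1(t)-\omega_2(t)=\ddbar\Psi=0$.
\end{proof}

\begin{remark}
If $\psi$ is the usual potential of $\omega_1$, then the integral in \eqref{eqn L1} equals $\psi-t\partial_t\psi+nt$. This quantity is familiar from the compact theory \cite{TZ,TW}.
\end{remark}

\section{Consequences and examples}\label{sec consequences}

\begin{proof}[Proof of Corollary~\ref{cor consequences}]
If $\Phi$ is a biholomorphism with $\Phi^*\omega_0=\omega_0$, then $\Phi^*\omega(t)$ is an instantaneously complete solution starting from $\omega_0$. Under the hypotheses of (ii), so is $(1-\lambda t)\omega_0$ while $\lambda t<1$. In both cases Theorem~\ref{thm main} identifies this solution with $\omega(t)$.
\end{proof}

Taking $\lambda=0$ shows that an instantaneously complete flow from a complete Ricci-flat K\"ahler metric is stationary, as in \cite[Theorem~A.1]{HP}.

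Theorem~\ref{thm main} also applies to every K\"ahler metric on every domain in $\mathbb C^n$, whatever its behavior at the boundary. Among flows smooth up to $t=0$, this answers the uniqueness question of Ge, Lin and Shen \cite[Remark~3.7]{GLS} for strictly pseudoconvex domains. The unit ball, with $\omega_0$ bounded by a multiple of the hyperbolic metric, is treated in \cite{HP}.

Finally, completeness of both flows is needed in Theorem~\ref{thm main}. The Euclidean metric on the unit disc is the initial value of a stationary incomplete flow, and also of the instantaneously complete flow of Giesen and Topping \cite{GT}.

\begin{thebibliography}{99}

\bibitem{Calabi} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. \textbf{25} (1958), 45--56.

\bibitem{CLT} A. Chau, K.-F. Li and L.-F. Tam, \emph{Longtime existence of the K\"ahler-Ricci flow on $\mathbb C^n$}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5747--5768.

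\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem{Fan} X.-Q. Fan, \emph{A uniqueness result of K\"ahler Ricci flow with an application}, Proc. Amer. Math. Soc. \textbf{135} (2007), 289--298.

\bibitem{GLS} H. Ge, A. Lin and L. Shen, \emph{The K\"ahler-Ricci flow on pseudoconvex domains}, Math. Res. Lett. \textbf{26} (2019); arXiv:1803.07761.

\bibitem{GT} G. Giesen and P. M. Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations \textbf{36} (2011), 1860--1880.

\bibitem{Gill} M. Gill, \emph{Convergence of the parabolic complex Monge-Amp\`ere equation on compact Hermitian manifolds}, Comm. Anal. Geom. \textbf{19} (2011), 277--303.

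\bibitem{Hamilton} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{HLT} S. Huang, M.-C. Lee and L.-F. Tam, \emph{Instantaneously complete Chern-Ricci flow and K\"ahler-Einstein metrics}, Calc. Var. Partial Differential Equations \textbf{58} (2019); arXiv:1902.04017.

\bibitem{HP} S. Huang and Z. Peng, \emph{Strong uniqueness for instantaneously complete Chern-Ricci flow}, arXiv:2610.08233.

\bibitem{HPb} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{Keller} J. B. Keller, \emph{On solutions of $\Delta u=f(u)$}, Comm. Pure Appl. Math. \textbf{10} (1957), 503--510.

\bibitem{Kotschwar} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.

\bibitem{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv preprint, 2025.

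\bibitem{Osserman} R. Osserman, \emph{On the inequality $\Delta u\ge f(u)$}, Pacific J. Math. \textbf{7} (1957), 1641--1647.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{TZ} G. Tian and Z. Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B \textbf{27} (2006), 179--192.

\bibitem{Topping} P. M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015), 1477--1492.

\bibitem{TW} V. Tosatti and B. Weinkove, \emph{On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. \textbf{99} (2015), 125--163.

\bibitem{Currents} \emph{K\"ahler-Ricci flow from positive closed currents on noncompact complex manifolds}, arXiv:2612.49307.

\end{thebibliography}

\end{document}
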